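\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sD}{\mathsf{D}}

\title{Second-order freeness and the Gaussian fluctuations of eigenvalues of non-self-adjoint polynomials in real and complex random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

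\begin{document}
\maketitle

\begin{abstract}
We prove a central limit theorem for the eigenvalues of non-self-adjoint polynomials in independent Gaussian random matrices, for all compactly supported $C^2$ test functions. It applies to every nonconstant polynomial in real Ginibre matrices, and to every nonconstant polynomial in complex Ginibre matrices and their adjoints. It also applies to every polynomial in real Ginibre matrices, their transposes and GOE matrices which is not formally isospectral with its own transpose. The covariance kernel is a sum of two logarithms of finite determinants, one for each of the two families of spoke diagrams of real second-order freeness. We also show that the eigenvalues follow the Brown measure with error $N^{-1+\kappa}$, for every $\kappa>0$, at every scale and near every point of the plane.
\end{abstract}

\section{Introduction}

Freeness determines the limit of the normalized trace of a polynomial in independent random matrices. Second-order freeness, introduced by Mingo and Speicher \cite{MS}, determines the Gaussian fluctuations of the unnormalized trace. Redelmeier \cite{Red} found the form which it takes for real Ginibre, GOE and real Wishart matrices. There the covariance is a sum over two families of annular spoke diagrams, the second of which has one circle reversed and carries the transpose.

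For a self-adjoint polynomial $P$, this calculus describes the fluctuations of the eigenvalues. For a typical polynomial in Ginibre matrices it does not. The eigenvalues spread over the plane, traces of powers detect only harmonic test functions, and the spectrum does not depend continuously on the $*$-moments.

Even the law of large numbers is recent in this setting. Convergence to the Brown measure was proved for quadratic polynomials in Ginibre matrices by Cook, Guionnet and Husson \cite{CGH}, and in every degree by Han. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} proved it for all polynomials in GUE matrices, and Han \cite{Han} extended this to non-Gaussian entries. For smooth test functions, the central limit theorem is known for one complex Ginibre matrix \cite{RV}, for one real Ginibre matrix \cite{Kop,CESr}, for one matrix with independent entries \cite{CESc,CESr}, and for products \cite{KOV}. To our knowledge it has been open for general polynomials, even quadratic ones such as $Z_1Z_2+Z_2Z_1$.

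We prove it here. Write $\Tr f(P)$ for the sum of $f$ over the eigenvalues of $P$. Theorem~\ref{main} states that the variables $\Tr f(P)-\E\Tr f(P)$ are asymptotically jointly Gaussian, with
\[
\lim_{N\to\infty}\operatorname{cov}\bigl(\Tr f(P),\Tr f'(P')\bigr)=\frac1{4\pi^2}\iint\nabla^2f(z)\,\nabla^2f'(w)\,\mathcal C(z,w)\,d^2z\,d^2w,
\]
where
\begin{equation}\label{kernel}
\mathcal C(z,w)=-\frac14\log\Bigl|\det\Bigl(I-\sum_aK_a\otimes K_a'^{\,T}\Bigr)\Bigr|-\frac14\log\Bigl|\det\Bigl(I-\sum_a\varepsilon_aK_a\otimes K_a'\Bigr)\Bigr|.
\end{equation}
The matrices $K_a=K_a(z)$ and $K_a'=K_a'(w)$ have a fixed size and are computed from $P$ and $P'$ by solving an algebraic equation. The sign $\varepsilon_a$ records the effect of transposition on the $a$th variable. The first term of (\ref{kernel}) sums the ordinary spoke diagrams. The second sums the reversed ones, and vanishes for complex matrices. The support of $f$ may contain edges and singular points of the Brown measure. Theorem~\ref{brown} gives the optimal exponent in the convergence to that measure.

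We assume that $P$ is not \emph{reciprocal} (Definition~\ref{recip}). This is automatic for nonconstant polynomials in real Ginibre matrices, and for nonconstant polynomials in complex Ginibre matrices and their adjoints. We do not treat reciprocal polynomials, such as the product of two GOE matrices, or non-Gaussian entries.

As in \cite{CESc}, we study $\log|\det(P-z)|$ and separate the contribution of the smallest singular values. For a single matrix, these are handled in \cite{CESc,CESr} by Dyson Brownian motion. The singular values of a polynomial do not follow such an autonomous equation. We show instead that an averaged ratio of characteristic polynomials approximately satisfies Bessel's equation, and that positivity selects the solution. We also need a local law which requires no stability assumption. It comes from a contraction property in the trace norm.

Several ideas are borrowed. Linearization and the Dyson equation are used as in \cite{HT,EKN}, and random characteristics as in \cite{SW}. The link between irreducible polynomials and irreducible pencils is due to Helton, Klep and Vol\v{c}i\v{c} \cite{HKV}. A boundedness result related to Lemma~\ref{bounded} is in \cite{Kar}. Eigenvector overlaps were estimated through two resolvents in \cite{CESe}. Bourgade and Huang \cite{BH} linearized microscopic loop equations by ratios of characteristic polynomials, and Guionnet, Huang and Wang \cite{GHW} derived such equations from overlap estimates for self-adjoint polynomials. Earlier bounds on least singular values of pencils are in \cite{CGH,CKMYZ,Han}. We prove the versions we need.

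Section~\ref{notation} fixes notation. In Section~\ref{models} we linearize the polynomial and study its Dyson equation. Section~\ref{resolvents} contains the estimates for one resolvent, for the determinant, and for two resolvents. In Section~\ref{asymptotics} we show that the smallest singular values at different points decorrelate. The main theorems are stated and proved in Section~\ref{theorems}.

\section{Notation and definitions}\label{notation}

\subsection{Polynomials and pencils}

Fix signs $\varepsilon_1,\dots,\varepsilon_d$. On $\C\langle x_1,\dots,x_d\rangle$ let $*$ and $t$ be the antilinear and linear involutions which reverse products and satisfy $x_a^*=x_a$ and $x_a^t=\varepsilon_ax_a$. On matrix coefficients they act by the adjoint and the transpose. For a word $u=a_1\cdots a_r$ we write $\check u$ for its reverse, and $J_u=J_{a_1}\cdots J_{a_r}$ for any tuple $(J_a)$.

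\begin{definition}\label{recip}
A polynomial $P$ is \emph{reciprocal} if $P$ and $P^t$ have the same characteristic polynomial whenever the $x_a$ are replaced by complex square matrices, with no symmetry imposed. A nonconstant $P$ is \emph{composite} if $P=\varphi(Q)$ for a one-variable polynomial $\varphi$ of degree at least $2$.
\end{definition}

Every nonconstant $P$ is $\varphi(Q)$ for some noncomposite $Q$. If $P$ is not reciprocal, neither is $Q$. We use two facts from \cite[Theorem A and Lemma 2.4]{Vol}.
\begin{enumerate}
\item[(V1)] If $P$ is nonconstant and noncomposite, then $P-z$ is not a product of two nonconstant polynomials, except for finitely many $z$.
\item[(V2)] If $P$ is nonconstant, then $\det P$ is nonconstant on sufficiently large matrices. In particular, $P-P(0)$ takes a value which is not nilpotent.
\end{enumerate}

\begin{definition}
A \emph{pencil} is a square matrix $L=L_0+\sum_{a\ge1}L_ax_a$. When $L_0$ is invertible we put $J_a=L_0^{-1}L_a$. We then call $L$ \emph{irreducible} if the $J_a$ are not all zero and have no common nontrivial invariant subspace. We write $L\sim L'$ if the tuples $(J_a)$ and $(J_a')$ are simultaneously similar.
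\end{definition}

\subsection{Random matrices}

Let $X_1,\dots,X_d$ be independent centred Gaussian Hermitian $N\times N$ matrices with
\[
\E\bigl[(X_a)_{ij}(X_a)_{kl}\bigr]=N^{-1}(\delta_{il}\delta_{jk}+\varepsilon_a\delta_{ik}\delta_{jl}).
\]
Thus $X_a$ is a GOE matrix if $\varepsilon_a=1$, and is $i$ times a real antisymmetric matrix if $\varepsilon_a=-1$. Let $X(t)$ be the Brownian motion with $X(0)=0$ and $X(1)=X$.

\begin{example}
If $\varepsilon_1=1$ and $\varepsilon_2=-1$, then $Z=(X_1+iX_2)/\sqrt2$ is a real Ginibre matrix, $Z^TZ$ is a real Wishart matrix, and $(X_1+X_2)/\sqrt2$ is a GUE matrix. A complex Ginibre matrix and its adjoint are linear combinations of two independent GUE matrices.

Suppose that $P$ is a nonconstant polynomial in real Ginibre variables without their transposes, or in GUE variables. Then $P$ and $P^t$ depend on linearly independent sets of variables. Setting the second set to zero and using (V2), we see that $P$ is not reciprocal.
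\end{example}

For a matrix $F$ with $N\times N$ blocks $F_{ij}$ of fixed size, put $\langle F\rangle=N^{-1}\sum_iF_{ii}$. We identify a matrix $B$ of fixed size with $B\otimes I_N$. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\rm tr}$, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable.

For a Hermitian pencil $\cL=A_0+\sum A_ax_a$, put
\[
W=\sum_aA_a\otimes X_a,\qquad H=A_0+W,\qquad S[B]=\sum_aA_aBA_a.
\]
Primes will refer to a second pencil evaluated at the same $X$. Note that $\cL^t(X)=H^T$.

Let $\tilde X$ be an independent copy of $X$, with expectation $\tilde\E$, and let $\partial$ be the derivative in the direction $\tilde X$. Gaussian integration by parts reads $\E\langle WF\rangle=\E\tilde\E\langle\tilde W\partial F\rangle$. The covariance of the entries gives
\begin{gather}
\tilde\E[\tilde WF\tilde W']=\sum_aA_a\langle F\rangle A_a'+\cT[F],\qquad \cT[F]_{ij}=\frac1N\sum_a\varepsilon_aA_aF_{ji}A_a',\label{c1}\\
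\tilde\E\bigl[\Tr(\tilde WF)\Tr(\tilde W'F')\bigr]=\mathsf q(F,F')+\mathsf q^t(F,F').\label{c2}
\end{gather}
Here $\mathsf q(F,F')$ is the trace of the linear map $B\mapsto\sum_a\langle FA_aBA_a'F'\rangle$, and $\mathsf q^t$ is the same expression with $F'$ and $\cL'$ replaced by $F'^T$ and $\cL'^t$. In particular,
\begin{equation}\label{c3}
\tilde\E|\Tr(\tilde WF)|^2\le\frac CN\sum_a\|A_aF\|_{\HS}^2,\qquad \|\langle\cT[F]F'\rangle\|\le\frac C{N^2}\|F\|_{\HS}\|F'\|_{\HS}.
\end{equation}

\subsection{The Dyson equation}

Let $s=(s_1,\dots,s_d)$ be a free semicircular family with trace $\tau$. The Brown measure of $P(s)$ is $\mu_P=\frac1{2\pi}\nabla^2u_P$, where $u_P(z)=\tau\log|P(s)-z|$.

For a Hermitian pencil and a matrix $Y>0$, put
\[
M=(\mathrm{id}\otimes\tau)(\cL(s)-iY)^{-1},\qquad V=\im M,\qquad U(Y)=(\Tr\otimes\tau)\log|\cL(s)-iY|.
\]
By \cite{HT,HRS}, $M$ is the unique solution with $V>0$ of
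\begin{equation}\label{dyson}
M^{-1}=A_0-iY-S[M].
\end{equation}
Taking imaginary parts gives
\begin{equation}\label{imag}
V=M(Y+S[V])M^*=M^*(Y+S[V])M.
\end{equation}
We have $dU=\Tr(V\,dY)$, and
\begin{equation}\label{U}
U(Y)=-\log|\det M|+\tfrac12\re\Tr(MS[M]).
\end{equation}
Indeed, the two sides have the same differential by (\ref{dyson}), and their difference tends to zero as $Y=yI\to\infty$.

Put $K_a=MA_a$. Call a tuple a \emph{row contraction} if $\sum K_aK_a^*\le I$, and \emph{strict} if the inequality is strict. By (\ref{imag}), both $\tilde K_a=V^{-1/2}K_aV^{1/2}$ and $V^{-1/2}M^*A_aV^{1/2}$ are strict row contractions. Hence $|\Tr(MS[M])|=|\sum\Tr\tilde K_a^2|$ is at most the size of the pencil. For two pencils we define
\[
T(B)=\sum_aMA_aBA_a'M',
\]
and we write $T^t$ for the same map for the pair $(\cL,\cL'^t)$. The determinants in (\ref{kernel}) are $\det(1-T)$ and $\det(1-T^t)$.

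\section{The matrix models}\label{models}

Until Section~\ref{theorems}, $P$ and $P'$ are noncomposite and not reciprocal, and may be equal. The points $z$ and $w$ range over a fixed disc. Constants may depend on $P$, $P'$ and the disc.

\subsection{Linearization}

Define linear maps on polynomials by $\partial_a1=0$ and $\partial_a(x_bg)=\delta_{ab}g$. Let $\mathcal V$ be the span of $1$ and of all $\partial_{a_1}\cdots\partial_{a_r}P$ with $r\ge1$. Choose a basis $q_1=1,q_2,\dots,q_m$ of $\mathcal V$ adapted to the filtration by degree, with $q_i(0)=0$ for $i\ge2$. Consider the identities
\[
P-z=(P(0)-z)q_1+\sum_ax_a\partial_aP,\qquad 0=q_i-\sum_ax_a\partial_aq_i\quad(i\ge2).
\]
Expanded in this basis, they define an $m\times m$ pencil $L=L^z$ with $Lq=(P-z)e_1$, where $q$ is the column of the $q_i$. Only $L_0=\diag(P(0)-z,1,\dots,1)$ depends on $z$.

Multiply $L$ on the right by the identity matrix with its first column replaced by $q$. The result is block triangular, and its diagonal blocks are $P-z$ and a unipotent triangular matrix. Hence
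\begin{equation}\label{det}
\det L(X)=\det(P(X)-z)
\end{equation}
for all matrix tuples $X$. Likewise $(\Tr\otimes\tau)\log|L(s)|=u_P(z)$.

\begin{lemma}\label{irr}
For almost every $z$, the pencil $L^z$ is irreducible and is equivalent to none of $(L^z)^*$, $(L^z)^t$, $(L^z)^{t*}$. For each $z\ne P(0)$, only finitely many $w$ make $L^z$ equivalent to one of $L'^w$, $(L'^w)^*$, $(L'^w)^t$, $(L'^w)^{t*}$.
\end{lemma}
\begin{proof}
By (V1) we may assume that $p=P-z$ has no nontrivial factorization and that $p(0)\ne0$. On $\mathcal V$ put $D_ag=\partial_ag-g(0)\partial_ap/p(0)$. Applying $\partial_a$ to $Lq=pe_1$ gives $J_aq=-D_aq$. So it suffices to show that a nonzero subspace $\mathcal U$ invariant under the $D_a$ is all of $\mathcal V$.

Choose a nonzero $g\in\mathcal U$ of least degree. Then $g(0)\neq0$, since otherwise some $D_ag=\partial_ag$ would be nonzero and of lower degree. Any element of $\mathcal U$ is a multiple of $g$ plus an element $g_1$ with $g_1(0)=0$, and $g_1=\sum x_aD_ag_1$. By induction on degree, $\mathcal U\subseteq\C\langle x\rangle g$. Since
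\[
g(0)p/p(0)=g-\sum_ax_aD_ag,
\]
$g$ is a right factor of $p$. As $\deg g<\deg p$, it is constant. Thus $\mathcal U$ contains $1$ and each $\partial_ap$, and is invariant under each $\partial_a$. So $\mathcal U=\mathcal V$.

Equivalent pencils have the same function $\det L(X)/\det L(0)$ on matrix tuples. For $L^z$ this is
\[
\det\bigl(I+(P(X)-P(0))/(P(0)-z)\bigr),
\]
which by (V2) is a nonconstant rational function of $z$ for suitable $X$. For $(L^z)^t$ it is the same expression in $P^t$, and for the adjoints it is a rational function of $\bar z$. A nonconstant holomorphic function agrees with an antiholomorphic one only on a null set. Since $P$ is not reciprocal, all the remaining assertions follow.
\end{proof}

The \emph{Hermitization} of $L^z$ is
\[
\cL^z=\begin{pmatrix}0&L^z\\(L^z)^*&0\end{pmatrix}.
\]
Its transpose $(\cL^z)^t$ is the Hermitization of $(L^z)^{t*}$. Put $\Gamma=\diag(I_m,-I_m)$, so that $\Gamma\cL\Gamma=-\cL$. For scalar $Y=\eta$ we write $M(\eta)$ and $V(\eta)$. Then
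\[
M^*=-\Gamma M\Gamma,\qquad V=\diag(V_1,V_2),\qquad \Tr V_1=\Tr V_2,
\]
the last identity because $\tau$ is a trace.

\subsection{Bulk and exterior points}

\begin{lemma}\label{bounded}
Let $L$ be irreducible. Then $\|M(\eta)\|$, $\|M(\eta)^{-1}\|$ and $\|V(\eta)\|\,\|V(\eta)^{-1}\|$ are bounded for $0<\eta\le1$. The bounds are uniform when the $L_a$, $a\ge1$, are multiplied by a common factor $r\in[\frac12,1]$.
\end{lemma}
\begin{proof}
Since $U(\eta)\le U(1)$, formula (\ref{U}) bounds $|\det M|$ from below. By (\ref{dyson}),
\begin{equation}\label{MA}
M(A_0-i\eta)=I+\sum_aK_a^2.
\end{equation}
Hence the matrices
\[
V^{-1/2}(A_0-i\eta)^{-1}A_aV^{1/2}=\Bigl(I+\sum_b\tilde K_b^2\Bigr)^{-1}\tilde K_a
\]
are bounded.

Let $\diag(h_1,h_2)$ be a limit of $V^{-1/2}/\|V^{-1/2}\|$ along a sequence with $\eta\to0$ and $r$ convergent. Its kernel is invariant under the matrices $A_0^{-1}A_a$, which form the direct sum of the tuples $(J_a)$ of $L^*$ and of $L$. So each $h_j$ is zero or invertible. If one were zero and the other invertible, then $\Tr V_1=\Tr V_2$ would fail far along the sequence. Both are therefore invertible, which bounds $\|V\|\|V^{-1}\|$. It follows that the $K_a$ are bounded. Now (\ref{MA}) bounds $M$, and (\ref{dyson}) bounds $M^{-1}$.
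\end{proof}

The function $(z,\eta)\mapsto M$ is semialgebraic, so $M(0)=\lim_{\eta\to0}M(\eta)$ exists. By Lemma~\ref{bounded}, $V(0)$ is either positive definite or zero. The tuples $M(0)A_a$ and $M(0)^*A_a$ are similar to row contractions.

The next lemma is a form of the Perron--Frobenius theorem for positive maps \cite{EH}.

\begin{lemma}\label{rigid}
Let $(K_a)$ and $(K_a')$ be row contractions, neither of which has a nontrivial invariant subspace. If $B=\sum K_aBK_a'^*$ and $\|B\|=1$, then $B$ is unitary and $K_aB=BK_a'$.
\end{lemma}
\begin{proof}
Let $\xi$ lie in the nonzero subspace on which $B$ is isometric. Then
\[
\|\xi\|^2=\|B\xi\|^2\le\sum_a\|BK_a'^*\xi\|^2\le\sum_a\|K_a'^*\xi\|^2\le\|\xi\|^2.
\]
Equality in the second inequality shows that this subspace is invariant under the $K_a'^*$. So $B$ is an isometry. Equality in the first gives $BK_a'^*\xi=K_a^*B\xi$. The range of $B$ is then invariant under the $K_a^*$, so $B$ is unitary.
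\end{proof}

\begin{lemma}\label{dichotomy}
Almost every $z$ is of one of the following two kinds, where all quantities are taken at $\eta=0$.
\begin{enumerate}
\item A \emph{bulk} point: $V>0$, and neither $(MA_a)$ nor $(M^*A_a)$ has a nontrivial invariant subspace. For the pair $(\cL,\cL)$, the kernel of $1-T$ is spanned by $\Gamma V$.
\item An \emph{exterior} point: $V=0$, and $(K_a)$ is similar to a strict row contraction.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ be as in Lemma~\ref{irr}, and suppose first that $V>0$. By (\ref{MA}), a subspace invariant under the $K_a$ is invariant under the $A_0^{-1}A_a$. Since $L\not\sim L^*$, the only nontrivial candidates are $\C^m\oplus0$ and $0\oplus\C^m$. Neither is invariant, because the $A_a$ are off-diagonal and the diagonal blocks $iV_j$ of $M$ are invertible. The same argument applies to $M^*$. Finally, $B=MS[B]M$ is equivalent to $\Gamma B=M^*S[\Gamma B]M$. By Lemma~\ref{rigid} and Schur's lemma, this forces $\Gamma B\in\C V$.

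Now suppose that $V=0$. Then $M$ is Hermitian and off-diagonal, and its lower left block $R$ satisfies
\[
R^{-1}=L_0-\sum_aL_aRL_a,\qquad K_a=\diag(R^*L_a^*,RL_a).
\]
By (\ref{MA}), the two blocks of $K_a$ have no nontrivial invariant subspaces, and they determine the classes of $L^*$ and of $L$. Put $k_a=RL_a$. The tuple $(R^*L_a^*)$ is similar to $(k_a^*)$. So it suffices to show that, for almost every such $z$, the spectral radius of $B\mapsto\sum k_aBk_a^*$ is less than $1$.

Otherwise, by semialgebraicity, the radius equals $1$ on a disc on which $R$ is real analytic and Lemma~\ref{irr} applies. Differentiating gives
\[
\partial_{\bar z}R=\sum_ak_a\,\partial_{\bar z}R\,(R^*L_a^*)^*.
\]
Since $L\not\sim L^*$, Lemma~\ref{rigid} shows that $R$ is holomorphic. The function $\det(I-\sum k_a(z)\otimes\overline{k_a(w)})$ is then holomorphic in $(z,\bar w)$. It vanishes for $w=z$, because the spectral radius of a positive map is an eigenvalue. So it vanishes identically. Lemma~\ref{rigid} gives $L^z\sim L^w$ throughout the disc, contradicting Lemma~\ref{irr}.
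\end{proof}

\subsection{Quantitative bounds}

Put $k=2m^2+2$, and consider the linear map on pairs of $m\times m$ matrices
\begin{equation}\label{border}
(B,B')\mapsto\bigl(\Tr(BL_0J_u)+\varepsilon_u\Tr(B'L_0J_{\check u})\bigr)_{3\le|u|\le k+1}.
\end{equation}

\begin{lemma}\label{constants}
There are functions $\fc(z),\fc(z,w)\ge2$ and a constant $c_0>0$ such that the sets $\{\fc>\lambda\}$ have measure at most $C\lambda^{-c_0}$, and the following hold for all $\eta,\eta',t\in[0,1]$.
\begin{enumerate}
\item $\fc(z)$ bounds $\|L_0^{-1}\|$ and the norm of a left inverse of (\ref{border}). It bounds $\|M(\eta)^{\pm1}\|$, for all the factors $r$ of Lemma~\ref{bounded}.
\item At a bulk point, $\fc(z)$ bounds $\|V(\eta)^{-1}\|$, $\|S[V(\eta)]^{-1}\|$ and the Lipschitz constant of $M(\eta)$. It also bounds the pseudo-inverse of $1-T$ for $(\cL^z,\cL^z)$ at $\eta=0$.
\item At an exterior point, $\fc(z)$ bounds $\|\cL^z(s)^{-1}\|$.
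\item $\fc(z)$ bounds $\|(1-tT)^{-1}\|$ for the pair $(\cL^z,(\cL^z)^t)$, and $\fc(z,w)$ bounds it for the pairs $(\cL^z,\cL'^w)$ and $(\cL^z,(\cL'^w)^t)$. Here $T$ is formed from $M(\eta)$ and $M'(\eta')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a semialgebraic function on a bounded set which is finite almost everywhere. It is continuous off a closed semialgebraic set of positive codimension, and it is bounded by a negative power of the distance to that set, by {\L}ojasiewicz's inequality \cite[Section 2.6]{BCR}. It therefore satisfies the stated tail bound. Suprema of semialgebraic families are semialgebraic. So it suffices to find semialgebraic bounds which are finite almost everywhere.

(1) Since $L\not\sim L^t$, the matrices $J_a\oplus\varepsilon_aJ_a^T$ generate $M_m(\C)\oplus M_m(\C)$ as a unital algebra. The words of length at least $3$ span an ideal. This ideal is nonzero in both summands, since an irreducible tuple is not nilpotent, so it is the whole algebra. By counting dimensions, lengths up to $k+1$ suffice. Thus (\ref{border}) is injective. The rest is Lemma~\ref{bounded}.

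(2) The $A_a$ have no common kernel, so $S[V]>0$. Differentiating (\ref{dyson}) gives $(1-T)\partial_\eta M=iM^2$, and we also have $\Tr(\Gamma\partial_\eta M)=0$. The map $B\mapsto((1-T)B,\Tr\Gamma B)$ is injective at $\eta=0$ by Lemma~\ref{dichotomy}. Hence $\partial_\eta M$ is bounded.

(3) Realize $s_a=\ell_a+\ell_a^*$ on the full Fock space, with $\ell_a^*\ell_b=\delta_{ab}$. By (\ref{MA}),
\[
M\cL(s)=\Bigl(I+\sum_aK_a\otimes\ell_a^*\Bigr)\Bigl(I+\sum_aK_a\otimes\ell_a\Bigr).
\]
The two Neumann series converge. Their norms are bounded by polynomials in $\|\sum_uK_uK_u^*\|$ and $\|\sum_uK_u^*K_u\|$, which are finite and semialgebraic.

(4) By compactness it suffices to show that $1-tT$ is always invertible. This is clear if $t<1$, or if one of the two tuples is similar to a strict row contraction. There remains the case of two bulk points with $t=1$ and $\eta=\eta'=0$. By Lemma~\ref{rigid} and (\ref{MA}), a fixed vector of $T$ would make the tuples $A_0^{-1}A_a$ of the two Hermitizations similar. Lemma~\ref{irr} excludes this almost everywhere.
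\end{proof}

\section{Resolvent calculations}\label{resolvents}

\subsection{One resolvent}

Let $\cL$ be a Hermitian pencil with bounded coefficients, and let $Y>0$. With $W_t=\sum A_a\otimes X_a(t)$, put
\begin{gather*}
G_t=\bigl(A_0+W_t-iY-(1-t)S[M]\bigr)^{-1},\\
Y_t=Y+(1-t)S[V],\qquad \Delta_t=\langle G_t\rangle-M.
\end{gather*}
Thus $G_0=M$ and $G_1=(H-iY)^{-1}$. We have the Ward identity
\[
G_tY_tG_t^*=G_t^*Y_tG_t=\im G_t.
\]
Define
\[
\mathfrak m_t=\int_0^t\Tr(G_s\,dW_s),\qquad \mathfrak d=\frac12\int_0^1\Tr(G_t\cT[G_t])\,dt.
\]

\begin{lemma}\label{local}
Fix $D>0$. Suppose that $N^{-D}\le Y\le N^D$, that $V\ge\theta Y^{-1}$, and that $N\theta\ge p\log^3N$ with $p\ge1$. For large $N$, the following hold outside an event of probability $Ce^{-p}$. For all $t\in[0,1]$,
\[
\|Y_t^{1/2}\Delta_tY_t^{1/2}\|\le\rho:=N^{-1}p\log^2N,\qquad \langle\im G_t\rangle\le2V.
\]
Both $\mathfrak d$ and the quadratic variation of $\mathfrak m$ are $O(\log N)$, and
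\begin{equation}\label{logdet}
\log|\det(H-iY)|=NU(Y)+\re(\mathfrak m_1-\mathfrak d)+O\Bigl(\frac{p^2\log^5N}{N\theta}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
By It\^o's formula and (\ref{c1}),
\[
dG=-G\,dW\,G+G\bigl(S[\Delta]+\cT[G]\bigr)G\,dt.
\]
Let $R_t$ solve $\dot R=-\frac12RY_t^{-1}S[V]$ with $R_0=Y_0^{1/2}$. Then $R_t^*R_t=Y_t$. Put
\[
\hat G=RGR^*,\quad\hat V=RVR^*,\quad\delta=R\Delta R^*,\quad \hat A_a=(R^*)^{-1}A_aR^{-1},
\]
and let $\hat S,\hat W,\hat\cT$ be formed from the $\hat A_a$. Put $\Sigma=\hat S[\hat V]$, so that $\dot R=-\frac12\Sigma R$. The hypotheses and the Ward identity give
\begin{gather*}
\hat V\ge\theta,\qquad \|\hat G\|\le1,\qquad \hat G\hat G^*=\hat G^*\hat G=\im\hat G,\\
\Sigma\le\omega_t:=\frac{C}{1-t+N^{-2D}}.
\end{gather*}
Note that $\int_0^1\omega_t\,dt=O(\log N)$.

Stop the process when $\|\delta\|$ reaches $\rho$. Until then $\langle\im\hat G\rangle\le(1+\rho/\theta)\hat V$, and hence
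\begin{equation}\label{AG}
\|\hat A_a\hat G\|_{\HS}^2+\|\hat G\hat A_a\|_{\HS}^2\le CN\omega_t.
\end{equation}
We have
\begin{gather*}
d\delta=d\mathfrak n+\mathcal G(\delta)\,dt+\langle\hat G\hat\cT[\hat G]\hat G\rangle dt,\\
d\mathfrak n=-\langle\hat G\,d\hat W\hat G\rangle,\qquad\mathcal G(B)=\langle\hat G\hat S[B]\hat G\rangle-\tfrac12(\Sigma B+B\Sigma).
\end{gather*}
By (\ref{AG}), the term containing $\hat\cT$ is $O(\omega_t/N)$. By (\ref{c3}) and (\ref{AG}), the entries of $\mathfrak n$ have quadratic variation $O(N^{-2}\log N)$. So $\sup\|\mathfrak n\|\le CN^{-1}\sqrt{p\log N}$ outside an event of probability $Ce^{-p}$.

The main point is that $\mathcal G$ is almost dissipative in the trace norm. Write $B=|B^*|^{1/2}O|B|^{1/2}$ with $O$ unitary. The Cauchy--Schwarz inequality gives
\begin{align*}
\|\langle\hat G\hat S[B]\hat G\rangle\|_{\rm tr}&\le\frac1N\sum_a\bigl\|\hat G\hat A_a|B^*|^{1/2}\bigr\|_{\HS}\bigl\||B|^{1/2}\hat A_a\hat G\bigr\|_{\HS}\\
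&\le\Bigl(1+\frac\rho\theta\Bigr)\frac{\Tr\Sigma|B^*|+\Tr\Sigma|B|}2.
\end{align*}
Any subgradient $O'$ of the trace norm at $B$ satisfies
\[
\Tr O'^*(\Sigma B+B\Sigma)=\Tr\Sigma|B^*|+\Tr\Sigma|B|.
\]
Hence $\re\Tr O'^*\mathcal G(B)\le(\rho/\theta)\omega_t\|B\|_{\rm tr}$. The first display also shows that $\mathcal G$ has norm $O(\omega_t)$.

The process $\delta-\mathfrak n$ is absolutely continuous, and we obtain
\[
\frac d{dt}\|\delta-\mathfrak n\|_{\rm tr}\le\frac\rho\theta\omega_t\|\delta-\mathfrak n\|_{\rm tr}+C\omega_t\bigl(\|\mathfrak n\|+N^{-1}\bigr).
\]
Since $\rho\log N\le\theta$, Gronwall's inequality gives $\|\delta\|\le CN^{-1}\sqrt p\log^{3/2}N<\rho$. So the process is not stopped.

Finally, It\^o's formula gives
\[
d\log\det G_t^{-1}=d\mathfrak m+\frac N2\Tr\bigl(MS[M]-\Delta S[\Delta]\bigr)dt-\frac12\Tr(G\cT[G])\,dt.
\]
Since $\theta\sum\hat A_a^2\le\Sigma$, we have $|\Tr\Delta S[\Delta]|=|\Tr\delta\hat S[\delta]|\le C\rho^2\omega_t/\theta$. Together with (\ref{U}) this proves (\ref{logdet}). The bounds on $\mathfrak d$ and on the variation of $\mathfrak m$ follow from (\ref{AG}).
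\end{proof}

\subsection{The determinant}

Put $h(z)=\log|\det(P(X)-z)|$. The following estimate is uniform up to polynomially small neighbourhoods of all singular points.

\begin{lemma}\label{determinant}
Fix $\kappa,D>0$ and $q\ge1$. For large $N$, and all $z$ with $\fc(z)\le N^D$,
\[
\|h(z)-Nu_P(z)\|_q\le N^\kappa.
\]
\end{lemma}
\begin{proof}
We may assume that $\kappa$ is small, and it suffices to prove the bound with $N^{3\kappa}$. Let $X^{(n)}$ be the upper left $n\times n$ corner of $X$. For $N/2\le n\le N$, this is our model in dimension $n$ with the $L_a$ multiplied by $r=\sqrt{n/N}$. Let $U_r$ be the corresponding function $U$, and put
\begin{gather*}
h_n=\log|\det L(X^{(n)})|,\qquad u_n=\tfrac n2U_r(0),\\
\xi_n=u_n-h_n,\qquad \gamma_n=\log^+\|L(X^{(n)})^{-1}\|.
\end{gather*}
By (\ref{det}), $\xi_N=Nu_P(z)-h(z)$. Formula (\ref{U}) gives $U_r(0)=O(\log N)$. Also $r\partial_rU_r=-\re\Tr(MS[M])$ is bounded. Thus $u_{n+k}-u_n=O(\log N)$.

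\emph{Regularization.} Fix $n$, and put $\theta=N^{-1+\kappa}$ and $\eta_*=N^{-D-1}$. Choose $Y$ to maximize $\theta\log\det Y-U(Y)$ subject to $Y\ge\eta_*$. Since $U(Y)\ge\log\det Y$, a maximum exists, and comparison with $Y=I$ gives $Y\le N^C$. Increasing $Y$ is always allowed, so $V\ge\theta Y^{-1}$. Comparison with $Y=\eta_*$ gives
\[
U(Y)-U(0)\le U(\eta_*)-U(0)+C\theta\log N\le C\theta\log N.
\]

Let $\mu_j$ be the eigenvalues of $Y^{-1/2}HY^{-1/2}$. Then
\begin{gather*}
\log|\det(H-iY)|-\log|\det H|=\frac12\sum_j\log(1+\mu_j^{-2}),\\
\Tr(Y\im G_1)=\sum_j\frac1{1+\mu_j^2}.
\end{gather*}
The same identities hold for $\cL(s)$. Since $(1+\mu^2)^{-1}\le\log(1+\mu^{-2})$, they give $\Tr(YV)\le C\theta\log N$.

Apply Lemma~\ref{local} with $p=\log^2N$. We find that $\log|\det(H-iY)|=2u_n+O(N^\kappa\log N)$ and $\Tr(Y\im G_1)\le CN^\kappa\log N$. We also have
\[
\log(1+\mu^{-2})\le\frac{C(1+\log^+|\mu|^{-1})}{1+\mu^2}.
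\]
So, outside an event of probability $Ce^{-\log^2N}$,
\begin{equation}\label{sandwich}
-N^{2\kappa}\le\xi_n\le N^{2\kappa}(1+\gamma_n).
\end{equation}

\emph{Adding a border.} Write
\[
X_a^{(n+k)}=\begin{pmatrix}X_a^{(n)}&\varepsilon_ag_a^T\\g_a&y_a\end{pmatrix},\qquad F=L(X^{(n)})^{-1}.
\]
Conditionally on $X^{(n)}$, the ratio
\[
Q=\frac{\det L(X^{(n+k)})}{\det L(X^{(n)})}=\det\Bigl(L(y)-\sum_{a,b}\varepsilon_a(L_b\otimes g_b)F(L_a\otimes g_a^T)\Bigr)
\]
is a polynomial of degree at most $2mk$ in the Gaussian entries of $g$ and $y$. Its constant term is $(\det L_0)^k$.

Let $u=a\,a_1\cdots a_l\,b$ with $1\le l\le k-1$. Consider the monomial
\[
(g_a)_{1i}\,(y_{a_1})_{12}\cdots(y_{a_l})_{l,l+1}\,(g_b)_{l+1,j}.
\]
The part of $Q$ which is quadratic in $g$ is $-\det L(y)$ times the trace of $L(y)^{-1}$ against the sum in the last determinant. Expand $L(y)^{-1}$ around $y=0$. The path $1,\dots,l+1$ can be traversed in two directions, so the coefficient of our monomial is
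\[
\pm(\det L_0)^k\bigl(\Tr(F_{ji}L_0J_u)+\varepsilon_u\Tr(F_{ij}L_0J_{\check u})\bigr).
\]
By Lemma~\ref{constants}(1), some coefficient of $Q$ has modulus at least $N^{-C}e^{\gamma_n}$. Expanding in Hermite polynomials, we conclude that the conditional $L^2$ norm of $Q$ is at least $N^{-C}e^{\gamma_n}$.

The Carbery--Wright inequality \cite{CW} states that a polynomial $Q$ of degree at most $l$ in Gaussian variables satisfies $\mathbb P(|Q|\le\lambda\|Q\|_2)\le Cl\lambda^{1/l}$. It follows that
\begin{equation}\label{step}
\xi_{n+k}\le\xi_n-\gamma_n+\chi_n,\qquad \chi_n\ge0,\quad\|\chi_n\|_q\le C\log N.
\end{equation}
Adding one row and column at a time, and using only the constant term, gives in the same way the crude bound $\|h_n\|_{2q}\le N^C$.

\emph{Iteration.} By (\ref{sandwich}), (\ref{step}) and the crude bound,
\[
\|\xi_{n+k}^+\|_q\le(1-N^{-2\kappa})\|\xi_n^+\|_q+C\log N.
\]
Iterating over the last $\lceil N^{3\kappa}\rceil$ steps gives $\|\xi_N^+\|_q\le CN^{2\kappa}\log N$. The negative part of $\xi_N$ is bounded by (\ref{sandwich}).
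\end{proof}

\subsection{Two resolvents}

In the next lemma, $\preceq$ denotes inequality up to a factor $N^{C\kappa}$, where $C$ does not depend on $\kappa$. Let $G=G_t$ and $G'=G_t'$ belong to two pencils, with $Y,Y'\ge N^{-D}$. Suppose that, for some $\eta\in[N^{-1},2]$, both satisfy
\begin{equation}\label{apriori}
\|M\|\preceq1,\qquad\|G\|\preceq\frac1\eta,\qquad\|G\|_{\HS}^2\preceq\frac N\eta,\qquad\|\Delta_t\|\preceq\frac1{N\eta}.
\end{equation}
These bounds follow from Lemma~\ref{local} and the Ward identity whenever $\|M\|\preceq1$, $\|Y_t^{-1}\|\preceq1/\eta$ and $N\rho\preceq1$.

\begin{lemma}\label{two}
Let $p\le N^\kappa$ be an even integer, and suppose that (\ref{apriori}) holds outside an event of probability $Ce^{-p\log^2N}$. For a deterministic $B$ with $\|B\|\le1$, put
\[
Q=\langle GBG'\rangle,\qquad \Xi=1+\|Q\|+\sqrt{\eta/N}\,\|GBG'\|_{\HS}.
\]
Then
\[
\|(1-tT)Q-MBM'\|_p\preceq\frac{\|\Xi\|_p}{N\eta}\preceq\frac1{N\eta^2}.
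\]
\end{lemma}
\begin{proof}
The second inequality is immediate from (\ref{apriori}). For the first, put
\[
\mathcal E=\langle W_tGBG'\rangle+tS[\langle G\rangle]Q+t\sum_aA_aQA_a'\langle G'\rangle.
\]
By the definition of $G$,
\begin{equation}\label{E}
\mathcal E=B\langle G'\rangle-(M^{-1}-tS[\Delta_t])Q+t\sum_aA_aQA_a'\langle G'\rangle.
\end{equation}
Thus $M\mathcal E$ differs from $MBM'-(1-tT)Q$ by a term $\preceq\Xi/(N\eta)$. Since (\ref{E}) is bounded by a power of $N$, the exceptional event is negligible in $L^p$.

Let $e$ be an entry of $\mathcal E$, and put $\varphi=e^{p/2-1}\bar e^{p/2}$. Integrate by parts in the first term of $\E[e\varphi]$. By (\ref{c1}), the derivative of $GBG'$ cancels the other two terms of $\mathcal E$, apart from terms containing $\cT$. By (\ref{c3}), those are at most
\[
CN^{-2}\|GBG'\|_{\HS}\bigl(\|G\|_{\HS}+\|G'\|_{\HS}\bigr)\preceq\Xi/(N\eta).
\]
To estimate the derivative of $\varphi$, use (\ref{c3}), (\ref{E}) and (\ref{apriori}):
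\[
\tilde\E\|\langle\tilde WGBG'\rangle\|^2\preceq\frac{\Xi^2}{N^2\eta},\qquad\tilde\E|\partial e|^2\preceq\frac{\Xi^2}{N^2\eta^3}.
\]
Therefore
\[
\E|e|^p\preceq\E\Bigl[\frac\Xi{N\eta}|e|^{p-1}+\frac{\Xi^2}{(N\eta)^2}|e|^{p-2}\Bigr],
\]
up to the contribution of the exceptional event. H\"older's inequality completes the proof.
\end{proof}

\section{Asymptotic calculations}\label{asymptotics}

Choose constants $0<\kappa_1\ll\kappa_2\ll\kappa_3\ll1$, starting with $\kappa_3$. Call $z$ \emph{good} if $\fc(z)\le N^{\kappa_1}$. For good $z$ put
\[
\eta_z=\begin{cases}N^{-1+\kappa_2}&\text{at a bulk point,}\\N^{-2\kappa_1}&\text{at an exterior point.}\end{cases}
\]
At an exterior point $V(\eta)\ge\eta/C$, because $\cL(s)$ is bounded. So in both cases Lemma~\ref{local} applies to $Y=\eta_z$, with $\theta=N^{-1+\kappa_2-\kappa_1}$.

Let $\sigma_i$ be the singular values of $L^z(X)$. Put
\[
\zeta(z)=\frac12\log|\det(H-i\eta_z)|-h(z)=\frac12\sum_i\log\bigl(1+\eta_z^2/\sigma_i^2\bigr).
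\]
Lemmas~\ref{local} and~\ref{determinant}, with $U(\eta)-U(0)\le C\fc(z)\eta$, show that $\|\zeta(z)\|_4\le N^{2\kappa_2}$ at good bulk points, and that $\|\zeta(z)\|_4\le N^C$ at good exterior points. The aim of this section is to show that $\zeta$ does not contribute to the fluctuations.

\subsection{Exterior points}

\begin{lemma}\label{exterior}
Uniformly over good exterior points, $\operatorname{var}\zeta(z)\to0$.
\end{lemma}
\begin{proof}
We use \cite[Theorem 1.2]{BBvH}. It states that, with probability at least $1-e^{-\lambda^2}$, the spectrum of a Hermitian Gaussian matrix of dimension $n$ lies within
\[
C\bigl((v\sigma)^{1/2}\log^{3/4}n+v\lambda\bigr)
\]
of the spectrum of its free model. Here $v^2$ is the norm of the covariance matrix of its entries, and $\sigma^2$ is the norm of the expected square of its centred part. For $H$ we have $v=O(N^{-1/2})$ and $\sigma=O(1)$. The free model is $\cL$ evaluated at free semicircular elements of variances $1+\varepsilon_a/N$.

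By Lemma~\ref{constants}(3), $\min\sigma_i\ge\frac12N^{-\kappa_1}$ outside an event of probability $e^{-N^{1/4}}$. So we may replace each $\sigma_i$ in $\zeta$ by $\max(\sigma_i,\frac12N^{-\kappa_1})$, at a cost $o(1)$ in $L^2$. Each summand then has Lipschitz constant at most $C\eta_z^2N^{3\kappa_1}=CN^{-\kappa_1}$. The Gaussian Poincar\'e inequality bounds the variance of the sum by $CN^{-2\kappa_1}$.
\end{proof}

\subsection{Overlaps of singular vectors}

For the rest of this section, $z$ and $w$ are good bulk points for $P$ and $P'$, with $\fc(z,w)\le N^{\kappa_3}$. Statements which concern only $z$ do not require a point $w$. The symbol $\preceq$ now allows a factor $N^{C\kappa_3}$. Write
\[
H=\cL^z(X),\qquad H_w=\cL'^w(X),\qquad G(\eta)=(H-i\eta)^{-1},
\]
and let $M=R+iV$ denote $M(0)$.

Let $p$ be an even integer of order $N^{\kappa_3}$. Apply Lemma~\ref{local}, with $p\log^2N$ in place of $p$, at $O(\log N)$ values of $\eta\in[N^{-1+2\kappa_3},1]$. These include a dyadic grid and the particular values used below. Outside an event of probability $Ce^{-p\log^2N}\log N$ we have, at these values,
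\begin{equation}\label{law}
\|\langle G(\eta)\rangle-M\|\preceq(N\eta)^{-1}+\eta.
\end{equation}
The function $\eta\im G(\eta)$ is increasing. Also $|G(\eta)|\le C\sum_{j\ge0}\im G(2^j\eta)$. So on the same event, for $N^{-1-\kappa_3}\le\eta\le1$,
\begin{equation}\label{norms}
\|G(\eta)\|_{\rm tr}\preceq N,\qquad\|G(\eta)\|_{\HS}^2\preceq N/\eta.
\end{equation}
The same holds for $H_w$ and for the transposes.

Call a pair $(H',B)$ with $\|B\|\le1$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $H'$ is one of $H^T$, $H_w$, $H_w^T$, and $B$ is arbitrary;
\item $H'=H$, and $\Tr(BV)=\Tr(B\Gamma V)=0$.
\end{itemize}
Let $\Pi$ and $\Pi'$ be the spectral projections of $H$ and $H'$ onto $[-N^{-2/3},N^{-2/3}]$.

\begin{lemma}\label{overlap}
There is an event $\Omega$, with $\mathbb P(\Omega^c)\le Ce^{-p}$, on which (\ref{law}) and (\ref{norms}) hold and $\|\Pi B\Pi'\|\preceq N^{-1/30}$ for all admissible pairs.
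\end{lemma}
\begin{proof}
By linearity it suffices to treat finitely many $B$. Take $\eta=N^{-2/3}$, $G=G(\eta)$ and $G'=(H'-i\eta)^{-1}$. Put
\[
\varkappa=\frac\eta N\Tr(\im G\,B\,\im G'\,B^*)=\frac{\eta^3}N\|GBG'\|_{\HS}^2\preceq1.
\]

We first bound $Q=\langle GBG'\rangle$ in terms of $\varkappa$. Work in eigenbases of $H$ and $H'$, and let $g_{ij}$ be the product of the moduli of the $i$th eigenvalue of $G$ and the $j$th eigenvalue of $G'$. For $\|B'\|\le1$, H\"older's inequality with exponents $6,3,2$ gives
\begin{align*}
|\Tr(GBG'B')|&\le\Bigl(\sum|B_{ij}|^2g_{ij}^2\Bigr)^{1/6}\Bigl(\sum|B_{ij}|^2g_{ij}^{1/2}\Bigr)^{1/3}\Bigl(\sum|B'_{ji}|^2g_{ij}\Bigr)^{1/2}\\
&\le\|GBG'\|_{\HS}^{1/3}\bigl(\|G\|_{\rm tr}\|G'\|_{\rm tr}\bigr)^{1/6}\bigl(\|G\|_{\HS}\|G'\|_{\HS}\bigr)^{1/2}.
\end{align*}
By (\ref{norms}), the quantity $\Xi$ of Lemma~\ref{two} satisfies $\Xi\preceq1+\varkappa^{1/6}/\eta$.

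Apply that lemma with $t=1$. Replacing $T$ by its value $T_0$ at $\eta=0$ costs $\preceq\eta\|Q\|\preceq1$. Hence
\[
\|(1-T_0)Q\|_p\preceq1+\frac{\|\varkappa\|_p^{1/6}}{N\eta^2}.
\]
By admissibility, the functional $Q\mapsto\Tr(QB^*)$ vanishes on the kernel of $1-T_0$. Lemma~\ref{constants} therefore gives the same bound for $\|\Tr(QB^*)\|_p$.

This argument also applies to the admissible matrices $\Gamma B$, $B\Gamma$ and $\Gamma B\Gamma$, which have the same $\varkappa$. Since $2i\im G=G+\Gamma G\Gamma$, the variable $\varkappa/\eta$ is a linear combination of the four resulting traces. Thus
\[
\|\varkappa\|_p\preceq N^{-2/3}+N^{-1/3}\|\varkappa\|_p^{1/6},\qquad\text{so}\qquad\|\varkappa\|_p\preceq N^{-2/5}.
\]
Finally, $\|\Pi B\Pi'\|_{\HS}^2\le4N\eta\varkappa$. Markov's inequality completes the proof.
\end{proof}

We record two consequences, valid on $\Omega$. Let $g,g'$ be functions with $|g(\sigma)|,|g'(\sigma)|\preceq|\sigma-i/N|^{-1}$. By (\ref{norms}),
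\[
\|g(H)\|_{\HS}\preceq N,\qquad\|g(H)(1-\Pi)\|_{\HS}\preceq N^{5/6},
\]
and similarly for $g'(H')$. Inserting $\Pi$ and $\Pi'$ on either side of $B$ gives
\begin{equation}\label{pair}
N^{-2}|\Tr(g(H)Bg'(H')B')|\preceq N^{-1/30}
\end{equation}
for admissible $(H',B)$ and $\|B'\|\le1$.

For the second consequence, put $v=\Tr V_1=\Tr V_2$. Let $\eta\ge N^{-1-\kappa_3}$ satisfy $\eta\preceq N^{-1}$. We claim that
\begin{equation}\label{single}
\|\langle G(\eta)\rangle-R-i\mathsf sV\|\preceq N^{-1/30},\qquad\text{where }\mathsf s=\frac{\Tr\im G(\eta)}{2Nv}.
\end{equation}
To see this, let $(H,B)$ be admissible, and put $\eta_0=N^{-5/6}$. Split $N^{-1}\Tr B(G(\eta)-G(\eta_0))$ according to $\Pi$. The part in the range of $\Pi$ is $\preceq\|\Pi B\Pi\|$ by (\ref{norms}). The other part is $\preceq\eta_0N^{2/3}$ by the resolvent identity. Applying (\ref{law}) at $\eta_0$ gives $|\Tr B(\langle G(\eta)\rangle-R)|\preceq N^{-1/30}$. So $\langle G(\eta)\rangle-R$ is this close to the span of $V$ and $\Gamma V$. Taking traces against $I$ and $\Gamma$, and using $\Tr\Gamma G(\eta)=0$, identifies the coefficients and proves (\ref{single}).

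\subsection{Loop equations}

Rescale the singular values by putting $y_i=(Nv\sigma_i)^2$, and define
\begin{gather*}
\sD(\alpha)=\prod_i(y_i+\alpha),\qquad\sS(\alpha)=\sum_i\frac1{y_i+\alpha},\\
\sZ(\alpha,\beta)=\sum_i\frac{y_i}{(y_i+\alpha)(y_i+\beta)}=\frac{\beta\sS(\beta)-\alpha\sS(\alpha)}{\beta-\alpha}.
\end{gather*}
The parameter $\alpha$ corresponds to $\eta=\sqrt\alpha/(Nv)$, and then $\mathsf s=\sqrt\alpha\,\sS(\alpha)$. Put
\[
\alpha_0=N^{-\kappa_3},\qquad\beta_1=(Nv\eta_z)^2,\qquad\beta_2=N^{4\kappa_2},
\]
so that $\beta_1\le N^{3\kappa_2}$. Split $\zeta=\zeta_0+\zeta_1$, where
\[
\zeta_0(z)=\frac12\log\frac{\sD(\alpha_0)}{\sD(0)},\qquad\zeta_1(z)=\frac12\log\frac{\sD(\beta_1)}{\sD(\alpha_0)}.
\]

Let $\Phi$ be either $1$ or $1+\zeta_1(w)$. On the triangle $\alpha_0\le\alpha\le\beta\le\beta_2$ define
\[
F=\Phi\,\frac{\sD(\alpha)}{\sD(\beta)},\qquad\phi(\alpha,\beta)=\E F,\qquad\psi(\alpha,\beta)=\E[F\sZ(\alpha,\beta)].
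\]

We have $0<F\le N^C$, and $F\ge\exp(-\beta_2\sS(\beta_2)\log(\beta_2/\alpha_0))$. Lemma~\ref{local} shows that $\beta_2\sS(\beta_2)\le2\sqrt{\beta_2}$ with probability at least $\frac12$. Thus $\phi\ge\frac12\exp(-N^{3\kappa_2})$. Since $\kappa_2\ll\kappa_3$, the event $\Omega^c$ contributes a superpolynomially small multiple of $\phi$ to each expectation below. In particular, by (\ref{norms}), $\phi$, $\psi$ and their derivatives of any fixed order are $\preceq\phi$.

We also have
\begin{equation}\label{lower}
\phi\preceq\psi.
\end{equation}
Indeed, take $\beta_3=N^{C\kappa_3}$ so large that (\ref{law}) gives $\frac12\le\mathsf s\le2$ at both $\beta_3$ and $100\beta_3$. Then, on $\Omega$,
\[
\sZ(\alpha,\beta)\ge\sZ(\beta_3,100\beta_3)\ge\frac1{33\sqrt{\beta_3}}.
\]

Call a function on the triangle \emph{negligible} if its modulus is $\preceq N^{-c}\phi$ for an absolute constant $c>0$. We write $\approx$ for equality up to a negligible function.

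\begin{lemma}\label{loop}
For $\gamma=\alpha$ and for $\gamma=\beta$,
\[
\E\bigl[F\bigl(\gamma\sS(\gamma)^2-1+\sZ(\gamma,\alpha)-\sZ(\gamma,\beta)\bigr)\bigr]\approx0.
\]
\end{lemma}
\begin{proof}
Let $\eta$ correspond to $\gamma$, and put $G=G(\eta)$ and $g_\gamma(\sigma)=\sigma/(\sigma^2+\eta^2)$. Put
\[
\mathcal E=\langle WG\rangle+S[\langle G\rangle]\langle G\rangle=I-(A_0-i\eta-S[\langle G\rangle])\langle G\rangle.
\]
Since $\tilde W$ is off-diagonal, $\Tr(\tilde WG)=\Tr(\tilde Wg_\gamma(H))$. Integration by parts gives
\begin{equation}\label{ibp}
\E[F\Tr\mathcal E]=-\E[F\Tr\langle\cT[G]G\rangle]+\frac1N\E\tilde\E\bigl[\Tr(\tilde Wg_\gamma(H))\,\partial F\bigr].
\end{equation}

The quadratic polynomial $\lambda\mapsto I-(A_0-S[R+\lambda V])(R+\lambda V)$ vanishes at $\lambda=\pm i$. So it equals $(1+\lambda^2)S[V]V$. Put $\nu=\Tr(VS[V])$; then $\nu^{\pm1}\preceq1$. By (\ref{single}), the left side of (\ref{ibp}) is $\approx\nu\E[F(1-\gamma\sS(\gamma)^2)]$.

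The first term on the right involves a linear combination of traces $N^{-2}\Tr(GBG^TB')$. It is negligible by (\ref{pair}).

For the last term, note that $\partial\log\sD(\alpha)=\Tr(\tilde Wg_\alpha(H))$. Likewise $\partial\Phi$ is a combination of such expressions for $H_w$. Apply (\ref{c2}). By (\ref{pair}) and $\Phi\ge1$, the terms coming from $\partial\Phi$ are negligible, and so are all the terms $\mathsf q^t$. With $g=g_\alpha-g_\beta$, there remains the expectation of $F$ times
\[
\frac1N\mathsf q(g_\gamma(H),g(H))=\frac1{N^2}\sum_{k,l}\Tr\bigl(g_\gamma(H)S[E_{kl}]g(H)E_{lk}\bigr),
\]
where the $E_{kl}$ are matrix units.

Let $I_1,I_2$ be the projections $(I\pm\Gamma)/2$. By (\ref{pair}), we may replace each of the two constant matrices $B$ in this trace by $\sum_jI_j\Tr(BI_jV)/v$. The functions $g_\gamma$ and $g$ are odd, so
\[
\Tr(g_\gamma(H)I_jg(H)I_{j'})=\mathbf 1_{j\ne j'}\sum_ig_\gamma(\sigma_i)g(\sigma_i).
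\]
For $j\neq j'$ we have $\Tr(S[I_jV]I_{j'}V)=\nu/2$. We obtain
\[
\frac{\nu}{N^2v^2}\sum_ig_\gamma(\sigma_i)g(\sigma_i)=\nu\bigl(\sZ(\gamma,\alpha)-\sZ(\gamma,\beta)\bigr).
\]
Dividing (\ref{ibp}) by $\nu$ gives the result.
\end{proof}

\subsection{Decorrelation}

\begin{lemma}\label{decorrelation}
We have $\|\zeta_0(z)\|_2\to0$ and $\operatorname{cov}(\zeta_1(z),\zeta_1(w))\to0$, uniformly in the points under consideration.
\end{lemma}
\begin{proof}
Put $\vartheta_\alpha=\alpha\partial_\alpha$, $\vartheta_\beta=\beta\partial_\beta$ and $\vartheta=\vartheta_\alpha+\vartheta_\beta$. Direct differentiation gives the first of the following relations. Lemma~\ref{loop}, with $(\alpha\sS(\alpha))'=\sZ(\alpha,\alpha)$, gives the other two:
\begin{equation}\label{system}
\vartheta\phi=-(\beta-\alpha)\psi,\qquad\vartheta_\alpha^2\phi\approx\alpha(\phi+\psi),\qquad\vartheta_\beta^2\phi\approx\beta(\phi-\psi).
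\end{equation}

These relations may be differentiated, and divided by $\beta-\alpha$, a bounded number of times. To justify this, note that $\phi$ changes by a bounded factor over distances $N^{-C\kappa_3}$. Let $e$ be a function whose first two derivatives are $\preceq\phi$. If $|e|\preceq N^{-c}\phi$, Taylor's formula with step $N^{-c/2}$ gives $|\nabla e|\preceq N^{-c/2}\phi$. If $|(\beta-\alpha)e|\preceq N^{-c}\phi$, then $|e|\preceq N^{-c/2}\phi$ where $\beta-\alpha\ge N^{-c/2}$. The bound on $\nabla e$ extends this to the rest of the triangle.

Apply $\vartheta_\alpha-\vartheta_\beta$ to the first relation of (\ref{system}), and compare with the difference of the other two. After division by $\beta-\alpha$ we obtain
\begin{equation}\label{wronsk}
(\vartheta_\alpha-\vartheta_\beta)\psi\approx\phi.
\end{equation}
Applying $\vartheta$ to the second relation gives
\[
-(\beta-\alpha)(\vartheta_\alpha^2\psi-\alpha\psi)\approx\alpha\bigl(\phi-(\vartheta_\alpha-\vartheta_\beta)\psi\bigr)\approx0.
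\]
Applying $\vartheta$ to (\ref{wronsk}) gives $(\vartheta_\alpha^2-\vartheta_\beta^2)\psi\approx-(\beta-\alpha)\psi$. By (\ref{lower}), and since $\kappa_3$ is small, the variables separate:
\begin{equation}\label{bessel}
\vartheta_\alpha^2\psi=(\alpha+O(\alpha_0^2))\psi,\qquad\vartheta_\beta^2\psi=(\beta+O(\alpha_0^2))\psi.
\end{equation}

The exact equation $\vartheta_\alpha^2y=\alpha y$ is solved by the modified Bessel functions $\mathsf I(\alpha)=I_0(2\sqrt\alpha)$ and $\mathsf K(\alpha)=K_0(2\sqrt\alpha)$. We select the solutions by positivity. Since
\[
\psi=\E\Bigl[\Phi\sum_j\frac{y_j}{(y_j+\beta)^2}\prod_{i\ne j}\frac{y_i+\alpha}{y_i+\beta}\Bigr],
\]
$\psi$ is a polynomial in $\alpha$ with nonnegative coefficients, and it is decreasing in $\beta$.

Put $r_1=\vartheta_\alpha\log\psi$ and $\bar r_1=\vartheta_\alpha\log\mathsf I$. Both are nonnegative. At $\alpha=\alpha_0$ both are $O(\alpha_0)$, because $\vartheta_\alpha\psi\le\vartheta_\alpha^2\psi$, and similarly for $\mathsf I$. By (\ref{bessel}),
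\[
\vartheta_\alpha(r_1-\bar r_1)=-(r_1+\bar r_1)(r_1-\bar r_1)+O(\alpha_0^2).
\]
Integrating forwards gives $r_1-\bar r_1=O(\alpha_0)$.

Next put $r_2=\vartheta_\beta\log\psi\le0$ and $\bar r_2=\vartheta_\beta\log\mathsf K\le-\sqrt\beta$. Their difference satisfies the analogous equation, and it is $\preceq1$ at $\beta=\beta_2$. We integrate backwards. For $\beta\le\beta_2/4$, the initial difference is damped by a factor at most $e^{-\sqrt{\beta_2}}$. So $r_2-\bar r_2=O(\alpha_0)$ there.

Now take $\alpha=\beta\le\beta_1$, where $\phi=\E\Phi$. The Wronskian identity gives $\bar r_1-\bar r_2=1/(2\mathsf I\mathsf K)$, and $\mathsf I\mathsf K=O(\log N)$. So (\ref{wronsk}) becomes
\begin{equation}\label{onepoint}
\frac{\E[\Phi\,\sZ(\beta,\beta)]}{\E\Phi}=2\mathsf I(\beta)\mathsf K(\beta)+O(\alpha_0\log^2N).
\end{equation}
The main term does not depend on $\Phi$. Lemma~\ref{loop} at $\alpha=\beta=\alpha_0$ also gives
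\begin{equation}\label{wegner}
\E\bigl[\Phi\,(\alpha_0\sS(\alpha_0))^2\bigr]\le2\alpha_0\E\Phi.
\end{equation}

We have
\[
\zeta_1(z)=\frac12\int_{\alpha_0}^{\beta_1}\Bigl(\alpha_0\sS(\alpha_0)+\int_{\alpha_0}^\beta\sZ(\gamma,\gamma)\,d\gamma\Bigr)\frac{d\beta}\beta.
\]
By (\ref{onepoint}) and (\ref{wegner}), the values of $\E[\Phi\zeta_1(z)]/\E\Phi$ for our two choices of $\Phi$ differ by $O(N^{4\kappa_2}\sqrt{\alpha_0})$. Since $\E\Phi\le1+N^{2\kappa_2}$, the covariance is $O(N^{6\kappa_2-\kappa_3/2})$.

Finally, take $\Phi=1$ in (\ref{wegner}). The event $\min y_i<\alpha_0$ has probability at most $8\alpha_0$. Outside it, $\zeta_0\le\alpha_0\sS(\alpha_0)$, and on it we use $0\le\zeta_0\le\zeta$. Therefore
\[
\|\zeta_0\|_2\le\sqrt{2\alpha_0}+(8\alpha_0)^{1/4}N^{2\kappa_2}\to0.\qedhere
\]
\end{proof}

\section{The main theorems}\label{theorems}

For noncomposite, nonreciprocal $P$ and $P'$, define $\mathcal C_{P,P'}(z,w)$ by (\ref{kernel}). Here $K_a=M(0)A_a$ is formed from $\cL^z$, and $K_a'$ is formed from $\cL'^w$ in the same way. This is defined almost everywhere. The eigenvalues of $T$ and $T^t$ lie in the closed unit disc, at distance at least $1/\fc(z,w)$ from $1$. So
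\begin{equation}\label{dominated}
|\mathcal C_{P,P'}(z,w)|\le C\log\fc(z,w),
\end{equation}
which is integrable. The same bound holds when the tuples are formed from $M(\eta)$ and $M'(\eta')$.

Composite polynomials require no separate formula. If $P=\varphi(Q)$, then $\Tr f(P)=\Tr(f\circ\varphi)(Q)$, and $f\circ\varphi$ is again in $C_c^2(\C)$.

\begin{theorem}\label{brown}
Let $P$ be any polynomial which is not reciprocal. Fix a disc and $\kappa,D>0$. For large $N$, every $f\in C_c^2(\C)$ supported in the disc, possibly depending on $N$, satisfies
\[
\Bigl\|\Tr f(P(X))-N\int f\,d\mu_P\Bigr\|_2\le N^\kappa\|\nabla^2f\|_{L^1}+N^{-D}\|\nabla^2f\|_{L^\infty}.
\]
\end{theorem}
\begin{proof}
Brown measures push forward under polynomial maps, and
\[
\|\nabla^2(f\circ\varphi)\|_{L^1}=\deg\varphi\,\|\nabla^2f\|_{L^1}.
\]
So we may assume that $P$ is noncomposite. We use Girko's identity
\begin{equation}\label{girko}
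\Tr f(P(X))=\frac1{2\pi}\int\nabla^2f(z)\,h(z)\,d^2z.
\end{equation}
Where $\fc(z)\le N^{D'}$, apply Lemma~\ref{determinant}. The remaining set has area $O(N^{-c_0D'})$. Since $\log|z-\lambda|$ is locally square integrable, $\E\int|h-Nu_P|^2d^2z=O(N^2)$ on the disc. For large $D'$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $P_1,\dots,P_l$ be polynomials which are not reciprocal, and let $f_1,\dots,f_l\in C_c^2(\C)$ be real. Then the random vector
\[
\bigl(\Tr f_j(P_j(X))-\E\Tr f_j(P_j(X))\bigr)_{j=1}^l
\]
converges in distribution to a centred Gaussian vector, and its covariance matrix converges to that of the limit. When the $P_j$ are noncomposite, the limiting covariances are
\[
\frac1{4\pi^2}\iint\nabla^2f_j(z)\,\nabla^2f_k(w)\,\mathcal C_{P_j,P_k}(z,w)\,d^2z\,d^2w.
\]
In general they are given by the same formula after the substitution $(\varphi(Q),f)\mapsto(Q,f\circ\varphi)$.
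\end{theorem}
\begin{proof}
We may assume that the $P_j$ are noncomposite. We show that each statistic (\ref{girko}) is the sum of a constant, the terminal value of a martingale, and a term tending to zero in $L^2$. We then compute the brackets of the martingales.

\emph{Points which are not good.} These have area $O(N^{-c_0\kappa_1})$. Argue as in Theorem~\ref{brown}, with $\kappa<c_0\kappa_1$. Their contribution to (\ref{girko}) is deterministic up to $o(1)$ in $L^2$.

\emph{Small singular values.} At good points, $h=\frac12\log|\det(H-i\eta_z)|-\zeta$. By Lemmas~\ref{exterior} and~\ref{decorrelation}, we may discard the fluctuations of $\zeta$ at exterior points and of $\zeta_0$ at bulk points.

The variance of $\int\nabla^2f\,\zeta_1$ over the good bulk points is a double integral of covariances. Pairs with $\fc(z,w)\le N^{\kappa_3}$ contribute $o(1)$ by Lemma~\ref{decorrelation}. The other pairs contribute $O(N^{4\kappa_2-c_0\kappa_3})=o(1)$.

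\emph{The martingale.} Apply Lemma~\ref{local} with $Y=\eta_z$ and $p=2\log^2N$. The error in (\ref{logdet}) tends to zero, and the exceptional event is negligible because all terms have polynomially bounded moments. Since $G_t^*=-\Gamma G_t\Gamma$, the martingale $\mathfrak m^z$ is real.

Put $\eta_t=N^{-1+\kappa_2}+1-t$. At both kinds of good point, $Y_t\ge N^{-C\kappa_1}\eta_t$. Hence (\ref{apriori}) holds with $\kappa=\kappa_1$ and $\eta=\eta_t$. By Lemma~\ref{two}, whenever $\|(1-tT)^{-1}\|\le N^{\kappa_1}$,
\begin{equation}\label{twolaw}
\bigl\|\langle G_tBG_t'\rangle-(1-tT)^{-1}(MBM')\bigr\|_2\le\frac{N^{C\kappa_1}}{N\eta_t^2}.
\end{equation}
The integral of the right side over $t$ is at most $N^{C\kappa_1-\kappa_2}=o(1)$.

The integrand of $\mathfrak d$ is a linear combination of entries of matrices $\langle G_tBG_t^T\rangle$. So (\ref{twolaw}), for the pair $(\cL^z,(\cL^z)^t)$, shows that $\mathfrak d$ is deterministic up to $o(1)$ in $L^2$. We conclude that
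\[
\Tr f(P(X))-\E\Tr f(P(X))=\mathfrak M_1+o(1)\quad\text{in }L^2,
\]
where
\[
\mathfrak M_t=\frac1{4\pi}\int_{\rm good}\nabla^2f(z)\,\mathfrak m_t^z\,d^2z.
\]

\emph{The brackets.} Let $z$ and $w$ be good for $P_j$ and $P_k$. By (\ref{c2}),
\[
[\mathfrak m^z,\mathfrak m'^w]_1=\int_0^1\bigl(\mathsf q(G_t,G_t')+\mathsf q^t(G_t,G_t')\bigr)dt.
\]
Suppose that $\fc(z,w)\le N^{\kappa_1}$. By (\ref{twolaw}), we may replace $\mathsf q(G_t,G_t')$ by the trace of the map $(1-tT)^{-1}T$, and similarly for $\mathsf q^t$. The bracket is real, so up to $o(1)$ in $L^1$ it equals
\[
-\log|\det(1-T)|-\log|\det(1-T^t)|,
\]
with $T$ and $T^t$ formed at $(\eta_z,\eta_w)$. This converges almost everywhere to $4\mathcal C_{P_j,P_k}(z,w)$, and it is dominated as in (\ref{dominated}).

The remaining pairs have measure $O(N^{-c_0\kappa_1})$. By Lemma~\ref{local} their brackets are $O(\log N)$ in $L^1$, so they do not contribute.

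Thus the brackets of the martingales $\mathfrak M$ at time $1$ converge in $L^1$ to the stated covariances. This proves the convergence of the covariances. The central limit theorem for continuous martingales proves the convergence in distribution.
\end{proof}

\begin{remark}
Wherever $T$ and $T^t$ have spectral radius less than $1$, expanding the logarithms in (\ref{kernel}) gives
\[
\mathcal C(z,w)=\frac14\re\sum_{p\ge1}\frac1p\sum_{|u|=p}\bigl(\Tr K_u\,\Tr K'_{\check u}+\varepsilon_u\Tr K_u\,\Tr K'_u\bigr).
\]
The two terms with $|u|=p$ are the two families of diagrams with $p$ spokes in \cite{Red}. For polynomials in GUE or complex Ginibre matrices, $\sum\varepsilon_aA_a\otimes A_a'=0$, and the second family is absent. When $P=P'$ and $w=z$ is a bulk point, $\det(1-T)=0$ by Lemma~\ref{dichotomy}. So the kernel is singular on the diagonal of the bulk.
\end{remark}

\begin{example}
Let $P=P'$ be one real Ginibre variable. Then $S[B]=\diag(B_{22},B_{11})$. For $|z|<1$,
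\[
M(0)=\begin{pmatrix}i\sqrt{1-|z|^2}&-z\\-\bar z&i\sqrt{1-|z|^2}\end{pmatrix}.
\]
For $|z|,|w|<1$ we find
\[
\det(1-T)=|1-z\bar w|^2-(1-|z|^2)(1-|w|^2)=|z-w|^2.
\]
Transposition replaces $w$ by $\bar w$, so
\[
\mathcal C(z,w)=-\tfrac12\log|z-w|-\tfrac12\log|z-\bar w|.
\]
This is the reflected Gaussian free field of \cite{CESr}. For a complex Ginibre matrix only the first term remains. It gives the variance $\frac1{4\pi}\int|\nabla f|^2$ of \cite{RV} for $f$ supported in the unit disc.
\end{example}

\end{document}
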